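\documentclass[preprint,aps,pra]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\cN}{{\cal N}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}

\begin{document}

\title{Microscopic theory of mode collapse and revival in a confined Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The collapse and revival of a collective mode is derived, with error bounds, from the Schr\"odinger equation of $N$ trapped bosons in the mean-field regime. The gas starts in its exact ground state and is excited by a resonant modulation of the trap. No mode is discarded. Under a nonresonance condition, Pitaevskii's phenomenological law is proved for up to $N^{1-\delta}$ quanta, for any $\delta>0$, and the signal is determined for times up to any power of $N$. At positive temperature the revival heights are given by an explicit product over the other modes. For the breathing mode of an isotropic trap with a Gaussian interaction of generic range, the nonresonance condition is verified, and the nonlinearity is shown to be nonzero, for all but countably many coupling constants.
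\end{abstract}

\maketitle

A collective mode of a Bose--Einstein condensate is usually studied by modulating the trap and then watching the cloud oscillate \cite{exp}. The oscillation consists of discrete quanta whose levels are not exactly equidistant. One therefore expects it to disappear without dissipation and to return later.

This effect was predicted by Kuklov et al.\ \cite{kuk} and by Pitaevskii \cite{pit}; see also Ref.~\cite{gra}. Pitaevskii replaced the gas by one oscillator whose classical frequency is $\omega_0(1+\nu E)$ at energy $E$, and assumed a coherent state with $\bar n$ quanta. With $\hbar=1$, the collapse and revival times are then
\begin{equation}
\tau_c^{-1}=\sqrt{\bar n/2}\;\omega_0^2|\nu| ,\qquad \tau_r=\frac{2\pi}{\omega_0^2|\nu|}.
\label{pit}
\end{equation}
We quote $\tau_r$ from Ref.~\cite{dal}, where $\nu$ was calculated for the lowest hydrodynamic modes. Dephasing by thermal quasiparticles was proposed in Ref.~\cite{echo}. These theories rest on reduced models whose errors are not controlled. The difficulty is that $\tau_r\sim N$, while the cubic coupling to the infinitely many other modes has coefficients of order $N^{-1/2}$.

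Rigorous results on the dynamics of a confined gas do not reach this time. The general norm approximations hold for $t\lesssim\log N$ \cite{lns}. Benedikter, Boccato and Morellini \cite{bbm} recently reached $t\ll\sqrt N$ for a fixed number of excitations of a homogeneous condensate. Their effective dynamics is quadratic and has no collapse. Bo{\ss}mann, Petrat and Seiringer \cite{bps} expanded each fixed energy level to all orders in $1/N$, but a highly excited mode involves levels whose index grows with $N$.

In this paper we derive Eq.~(\ref{pit}) from the many-body Hamiltonian. The single oscillator, its coherent state and the classical value of $\nu$ all come out of the proof. The tool is a quantum Birkhoff normal form, known for finitely many degrees of freedom \cite{sjo}. As in the classical theory of nonlinear waves \cite{bou}, we remove only the terms that excite empty modes, which avoids small denominators. We first state and prove the general result, and then apply it to the breathing mode.

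We put the atomic mass equal to one and consider, in any dimension,
\begin{equation}
H_N=\sum_{i=1}^N\Big[-\tfrac12\Delta_i+V({\bf r}_i)\Big]+\frac1{N-1}\sum_{i<j}w({\bf r}_i-{\bf r}_j).
\end{equation}
The trap $V$ is continuous and grows at least as a positive power of $r$. The interaction $w\ge0$ has a nonnegative integrable Fourier transform. Neither depends on $N$, and $w$ need not be small. We write $(\rho,\rho')=\iint\rho({\bf r})w({\bf r}-{\bf r}')\rho'({\bf r}')$.

Let $\varphi>0$ be the normalized Hartree ground state, with energy per atom $e_H$ and chemical potential $\mu$. On the functions orthogonal to $\varphi$, define $D=-\frac12\Delta+V+w*\varphi^2-\mu$, and let $K$ be the projected operator with kernel $\varphi({\bf r})w({\bf r}-{\bf r}')\varphi({\bf r}')$. The spectrum of $D$ is discrete and positive. For $\chi\perp\varphi$, the Hartree energy of $(1-\|\chi\|^2)^{1/2}\varphi+\chi$ is $e_H+E_2+E_3+E_4+\dots$, where
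\begin{gather}
E_2=\langle\chi,D\chi\rangle+\tfrac12(\rho_1,\rho_1),\quad E_3=(\rho_1,\rho_2),\quad
E_4=\tfrac12(\rho_2,\rho_2)-\tfrac12\|\chi\|^2(\rho_1,\rho_1),\nonumber\\
\rho_1=\varphi(\chi+\chi^*),\qquad \rho_2=|\chi|^2-\|\chi\|^2\varphi^2 .
\label{cl}
\end{gather}

We use two known facts \cite{gs,lnss,nns}. First, there is a real Bogoliubov transformation $\chi=\sum_j(u_ja_j+v_ja_j^\dagger)$, with $\sum_j\|v_j\|^2<\infty$, that brings the normally ordered quantization of $E_2$ to the form $E_B+H_0$, where $H_0=\sum_j\omega_ja_j^\dagger a_j$. The $\omega_j^2$ are the eigenvalues of $D^{1/2}(D+2K)D^{1/2}$; they are positive and tend to infinity. Second, for each fixed $\ell$, the $\ell$th eigenvalue of $H_N-Ne_H$, counted with multiplicity, converges to that of $E_B+H_0$.

The label $j=0$ is given to the driven mode, which need not be the lowest. We shall assume one of the following conditions.

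(A) No positive integer multiple of $\omega_0$ is a finite sum of frequencies $\omega_j$ with $j\ne0$, repetitions being allowed.

(B) The $\omega_j$ are linearly independent over the rationals.

\noindent Condition (A) allows any degeneracies and resonances among the other modes.

The nonlinear coefficients are defined classically. Insert $a_j=\sqrt{I_j}e^{-i\omega_jt}$ in Eq.~(\ref{cl}), with finitely many $I_j\ne0$, and expand the force on mode $i$ as $\partial E_3/\partial a_i^*=\sum_\Lambda G_{i\Lambda}e^{-i\Lambda t}$. With a bar for the time average, put
\begin{equation}
Q(I)=\overline{E_4}-\sum_{i,\Lambda}\frac{|G_{i\Lambda}|^2}{\omega_i-\Lambda},\qquad
b_j=\frac{\partial^2Q}{\partial I_0\,\partial I_j},\qquad b=b_0 .
\label{Q}
\end{equation}
Under (A) we take only $I_0\ne0$, so that $\Lambda=0,\pm2\omega_0$. The quadratic form $Q$ is the anharmonic energy of classical perturbation theory. The classical frequency is thus $\omega_0+bI_0$ at energy $E=N\omega_0I_0$, which means that
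\begin{equation}
\nu=\frac{b}{N\omega_0^2}.
\label{nu}
\end{equation}

Let $F$ be any bounded real function that couples to the mode, normalized by $\int\varphi F(u_0+v_0)=1$. It may couple to all the other modes as well. Put $\hat F=\sum_iF({\bf r}_i)-N\int F\varphi^2$. The gas evolves from $t=-T$ with the Hamiltonian
\begin{equation}
H_N+\lambda(t)\hat F,\qquad \lambda(t)=\frac{2\epsilon}{T}f(t/T)\sin\omega_0t,\qquad \epsilon=\sqrt{M/N}.
\end{equation}
Here $f$ is real, smooth and compactly supported in $(-1,0)$, with $\int f=1$. The drive is thus off for $t\ge0$. The parameters $M\ge1$ and $T$ depend on $N$ and satisfy, for some fixed $\delta>0$,
\begin{equation}
T\ge N^\delta,\qquad \vartheta\equiv\epsilon^2T+1/T\to0 .
\label{par}
\end{equation}
Every $M\le N^{1-2\delta}$ is allowed, for example with $T=1/\epsilon$. The signal is the exact expectation value $x(t)=\langle\hat F\rangle_t/(2\sqrt{NM})$.

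{\it Theorem.} (i) Assume (A), and let the gas start in the ground state of $H_N$. There are numbers $\bar n=M[1+O(\vartheta)]$, $\kappa=[b+O(\epsilon^2)]/N$ and $\omega'=\omega_0+O(\epsilon^2)$ such that, for $0\le t\le N^2/M$,
\begin{equation}
x(t)={\rm Re}\,\exp\big[-i\omega't+\bar n(e^{-i\kappa t}-1)\big]+O(\vartheta+tM/N^2).
\label{main}
\end{equation}
Moreover, for each fixed $p$ there are such an $\bar n$ and a real polynomial $\cE$, of the form (\ref{E}) below, for which
\begin{equation}
x(t)=\sum_ne^{-\bar n}\frac{\bar n^n}{n!}\cos\big\{[\cE(n+1)-\cE(n)]t\big\}+O(\vartheta),\qquad 0\le t\le N^p .
\label{long}
\end{equation}

(ii) Assume (B), and let the gas start in the Gibbs state of $H_N$ at a fixed inverse temperature $\beta$. Let $t_N=o(N^2/M)$. There are numbers with $\bar n/M\to1$, $N\kappa\to b$ and $\omega'\to\omega_0$ such that, uniformly for $0\le t\le t_N$,
\begin{equation}
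x(t)={\rm Re}\Big\{\frac{e^{-i\omega't}}{z_0^2}\exp\Big[\frac{\bar n(e^{-i\kappa t}-1)}{z_0}\Big]\prod_{j\ne0}\frac1{z_j}\Big\}+o(1),\qquad
z_j=1+\frac{1-e^{-i\kappa_jt}}{e^{\beta\omega_j}-1},
\label{th}
\end{equation}
where $\kappa_0=\kappa$ and $\kappa_j=b_j/N$ for $j\ne0$.

Suppose that $b\ne0$ and $M\to\infty$. The envelope in Eq.~(\ref{main}) is $\exp[-\bar n(1-\cos\kappa t)]$, the familiar one of a Kerr oscillator \cite{mil}. By Eq.~(\ref{nu}), its collapse and revival times are asymptotically those of Eq.~(\ref{pit}). The revivals are complete, and Eq.~(\ref{main}) covers any number $o(N/M)$ of them. In case (ii), $\tau_c$ is multiplied by $\sqrt{\tanh(\beta\omega_0/2)}$, and the height of the $k$th revival tends to
\begin{equation}
\prod_{j\ne0}\Big[1+\frac{\sin^2(\pi kb_j/b)}{\sinh^2(\beta\omega_j/2)}\Big]^{-1/2}\ \ge\ \prod_{j\ne0}\tanh\frac{\beta\omega_j}{2}>0 .
\end{equation}

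We begin the proof by separating the condensate. Put
$\tilde w({\bf r},{\bf r}')=w({\bf r}-{\bf r}')-w*\varphi^2({\bf r})-w*\varphi^2({\bf r}')+(\varphi^2,\varphi^2)$.
Then $H_N-Ne_H=\sum_iD_i+(N-1)^{-1}\sum_{i<j}\tilde w({\bf r}_i,{\bf r}_j)$, where $D\varphi=0$. Following Ref.~\cite{lnss}, we identify the $N$-atom space with the part $\cN'\le N$ of the Fock space of noncondensed atoms, $\cN'$ being their number. Since $\int\tilde w({\bf r},{\bf r}')\varphi^2({\bf r}')d{\bf r}'=0$, the operator $H_N-Ne_H$ becomes exactly
\begin{equation}
\cH=\hat D+\frac{(N-\cN')\hat K+K_4+\big[K_2\sqrt{(N-\cN')(N-\cN'-1)}+K_3\sqrt{N-\cN'}+{\rm h.c.}\big]}{N-1}.
\label{H}
\end{equation}
Here $\hat D$ and $\hat K$ are the second quantizations of $D$ and $K$. In terms of the field $\chi$, with primes for the argument ${\bf r}'$,
\[
K_2=\tfrac12\iint\tilde w\,\chi^\dagger\chi'^\dagger\varphi\varphi',\quad
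K_3=\iint\tilde w\,\chi^\dagger\chi'^\dagger\chi'\varphi,\quad
K_4=\tfrac12\iint\tilde w\,\chi^\dagger\chi'^\dagger\chi'\chi .
\]
Similarly,
\begin{equation}
\hat F=\Big[\int F\varphi\chi^\dagger\,\sqrt{N-\cN'}+{\rm h.c.}\Big]+\int\Big(F-\int F\varphi^2\Big)\chi^\dagger\chi .
\label{F}
\end{equation}
On the unphysical part $\cN'>N$ we set $\cH=\hat D$ and $\hat F=0$. The kernel $\tilde w$ is bounded and positive semidefinite, so that
\begin{equation}
\cH\ge\hat D-C\ge c\,\cN'-C .
\label{low}
\end{equation}
Here and below the constants do not depend on $N$ or $t$.

By a monomial we mean a normally ordered product of $d_+$ creation and $d_-$ annihilation operators, integrated against an $N$-independent kernel that is a bounded operator from the $d_-$-particle to the $d_+$-particle space. Its degree is $d=d_++d_-$. The operators $\hat K,K_2,K_3,K_4$ are monomials because $\tilde w$ is bounded. A product of monomials is a finite sum of monomials, and each contraction lowers the degree by two. The Bogoliubov transformation preserves such sums. Indeed, every exchange of a creation and an annihilation operator, and every new contraction, involves the Hilbert--Schmidt matrix of the $v_j$, which keeps the kernel bounded. With $\cN=\sum_ja_j^\dagger a_j$, a monomial $X$ obeys
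\begin{equation}
\|X\psi\|\le C\|(\cN+1)^{d/2}\psi\| .
\label{X}
\end{equation}
In particular, equal powers of $\cN+1$ and $\cN'+1$ bound each other.

Call a family of vectors {\it tame} if $\|(\cN+1)^r\psi\|\le C_rM^r$ for every $r\ge0$. For operators, $A=O(\eta)$ will mean that $A/\eta$ maps tame families to tame families. The projector $\Pi$ on $\cN\le N$ satisfies $1-\Pi=O(N^{-r})$ for every $r$, because $M/N\le N^{-\delta}$ for large $N$. A {\it term of order} $(k,l)$ is an operator
\begin{equation}
\epsilon^kT^{-l}M^{1-d/2}\,h(t/T)\,e^{i\sigma\omega_0t}X,\qquad d\le k+2 .
\label{term}
\end{equation}
Here $X$ is a monomial of degree $d$ in the $a_j,a_j^\dagger$, $\sigma$ is an integer, and $h$ and each of its derivatives are bounded uniformly in $N$. For $l\ge1$ we require $h$ to vanish outside the support of $f$. For $l=0$ we require the term to be $N^{-k/2}X$, with $k-d$ even. The {\it total order} is $k+l$.

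These terms have three properties. First, by Eq.~(\ref{X}), a term is $O(\epsilon^kT^{-l}M)$. Since $\epsilon$ and $1/T$ are at most $N^{-\delta/2}$, terms of high enough total order are smaller than any prescribed inverse power of $N$. Second, orders add under commutation. The part of a commutator with $q\ge1$ contractions has degree $d=d_1+d_2-2q$, and its power of $M$ is $M^{1-d/2}M^{1-q}$. Third, the restriction $d\le k+2$ gives, for every term $A$,
\begin{equation}
\|\Pi A\Pi\psi\|\le CT^{-l}\|(\cN+M)\psi\|,\qquad
\big|\langle[(\cN+M)^r,\Pi A\Pi]\rangle_\psi\big|\le C_rT^{-l}\langle(\cN+M)^r\rangle_\psi .
\label{gr}
\end{equation}
The second bound follows from the first because $A$ changes $\cN$ by at most $d$. If $S$ is an anti-Hermitian finite sum of terms, Gronwall's inequality now shows that the unitaries $e^{\theta\Pi S\Pi}$, $|\theta|\le1$, preserve tameness.

Expand the coefficients in Eqs.~(\ref{H}) and (\ref{F}) in $\cN'/N$ and $1/N$. After the leading power of $N$ is taken out, the remainder beyond order $r$ is bounded by $C[(\cN'+1)/N]^{r+1}$ for all values of $\cN'$. Hence, for any $P$, the operator $\cH+\lambda\hat F$ equals $E_B+H_0$, plus finitely many terms of total order at least one, plus $O(N^{-P})$. We drop the constant $E_B$.

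We can now construct the normal form. Let $J=\{0\}$ in case (A), and let $J$ be any finite set of modes containing $0$ in case (B). Let $\cF_J$ be the subspace in which the modes outside $J$ are empty. Each monomial is a finite sum of products
\[
\prod_{j\in J}(a_j^\dagger)^{r_j}a_j^{r_j'}\;Y,
\]
where $Y$ creates $q_+$ and annihilates $q_-$ quanta outside $J$. Put $\Gamma=\sigma\omega_0+\sum_{j\in J}(r_j-r'_j)\omega_j$. We {\it keep} a term if $q_+\ge1$ and $q_-\ge1$; such a term annihilates $\cF_J$. We also keep it if $q_+=q_-=0$ and $\Gamma=0$.

Every other term, or its adjoint, has $q_-=0$. The kernel of $Y$ is then a $q_+$-particle vector. In the mode basis, the operation $X\mapsto[H_0,X]+\sigma\omega_0X$ multiplies its components by
\begin{equation}
{\cal L}=\Gamma+\omega_{i_1}+\dots+\omega_{i_{q_+}},\qquad i_1,\dots,i_{q_+}\notin J .
\end{equation}
These numbers are nonzero: by definition if $q_+=0$, and by (A) or (B) otherwise. Since $\omega_i\to\infty$, only finitely many lie in any bounded interval. Therefore ${\cal L}^{-1}$ is bounded, and ${\cal L}^{-1}X$ is again a monomial. Note that ${\cal L}$ does not depend on the number of quanta in the driven mode.

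Suppose that all terms of total order below $o$ are of the kept type. Write the remaining terms of total order $o$ as $\sum(A+A^\dagger)$, with $q_-=0$ in each $A$. Put $B={\cal L}^{-1}A$ and $S=\sum(B^\dagger-B)$. Then
\begin{equation}
[H_0-i\partial_t,S]=-\sum(A+A^\dagger)+\text{terms of total order }o+1 ,
\end{equation}
where the last terms come from differentiating $h(t/T)$. Conjugate the Schr\"odinger operator by $e^{\Pi S\Pi}$ and use Taylor's formula in nested commutators, with integral remainder. The cutoffs commute with $H_0$ and can be removed from the commutators at a cost $O(N^{-P})$. The remainder is $O(N^{-P})$ if enough commutators are retained, because the exponentials preserve tameness. For the same reason, earlier remainders stay $O(N^{-P})$. The unwanted terms of total order $o$ cancel, and all new terms have higher total order.

After finitely many steps we have a unitary $\cU(t)$ that preserves tameness and satisfies
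\begin{equation}
\cU^\dagger(\cH+\lambda\hat F-i\partial_t)\,\cU=H_0+Z(t)-i\partial_t+O(N^{-P}),
\label{nf}
\end{equation}
where $Z$ is a Hermitian sum of kept terms. The unitary equals one constant operator $\cU_0$ for $t\le-T$ and for $t\ge0$. These manipulations are legitimate on the domain of $H_0$. That domain is preserved because $\Pi S\Pi$ and its commutator with $H_0$ are bounded. It lies in the domain of $\cH$ because $H_0-\hat D$ is bounded relative to $\cN+1$.

The operator $Z$ leaves $\cF_J$ invariant. There, the condition $\Gamma=0$ forces $r_j=r'_j$ for $j\ne0$, so the occupation numbers of these modes are conserved. When the drive is off, $r_0=r'_0$ as well. Then $H_0+Z$ is diagonal on $\cF_J$, with eigenvalues
\begin{equation}
\cE({\bf n})=\sum_{j\in J}\omega_jn_j+\sum_{r\ge1}N^{-r}Q_{r+1}({\bf n}).
\label{E}
\end{equation}
The sum is finite, and $Q_{r+1}$ is an $N$-independent real polynomial of degree at most $r+1$. Half-integer powers of $N$ are absent because they come with monomials of odd degree.

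Let us check that the quadratic part of $Q_2$ is the classical form (\ref{Q}). Write $\cH=H_0+N^{-1/2}H_1+N^{-1}H_2+\dots$. By Eq.~(\ref{H}), the highest-degree parts of $H_1$ and $H_2$ have the symbols $E_3$ and $E_4$. Let $N^{-1/2}S_1$ be the first generator with the drive off. The kept part of $H_1$ annihilates $\cF_J$, so $Q_2$ is the diagonal of $H_2+\frac12[H_1,S_1]$ on $\cF_J$. Its quartic part contains only single contractions. Let $E_3^\Omega$ be the part of $E_3$ that raises $H_0$ by $\Omega$. Its generator is $-E_3^\Omega/\Omega$, and the single contractions give
\[
-\frac12\sum_{i}\sum_{\Omega\ne0}\frac{|\partial E_3^\Omega/\partial a_i^*|^2-|\partial E_3^{-\Omega}/\partial a_i^*|^2}{\Omega}
=-\sum_{i}\sum_{\Omega\ne0}\frac{|\partial E_3^\Omega/\partial a_i^*|^2}{\Omega}.
\]
The derivatives are taken with the amplitudes outside $J$ equal to zero, where those of the kept terms vanish. The function $\partial E_3^\Omega/\partial a_i^*$ oscillates with frequency $\Lambda=\omega_i-\Omega$, and we obtain Eq.~(\ref{Q}).

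We turn to the dynamics. Fix an $N$-independent occupation state $|{\bf m}\rangle$ in $\cF_J$, taking the vacuum in case (A). By Eq.~(\ref{nf}), $\|[\cH-\cE({\bf m})]\,\cU_0|{\bf m}\rangle\|\le CN^{-P}$. The limiting level $\sum_j\omega_jm_j$ of $H_0$ is simple and isolated. By the convergence of the spectrum, exactly one eigenvalue of $\cH$ approaches it, and the others stay at a fixed distance. The corresponding exact eigenvector is therefore $\cU_0|{\bf m}\rangle$, up to a phase and an error $O(N^{-P})$.

Start the gas in this eigenvector and call its signal $x_{\bf m}$. Let $\xi(t)$ evolve from $\xi(-T)=|{\bf m}\rangle$ under $H_0+\Pi Z\Pi$, in the finite-dimensional space $\Pi\cF_J$. It is tame uniformly in time. Indeed, the terms with $l=0$ conserve $\cN$, while those with $l\ge1$ obey Eq.~(\ref{gr}) and act only for a time $T$. By Duhamel's formula and Eq.~(\ref{nf}), the exact state differs from $\cU(t)\xi(t)$ in norm by at most $C(1+t+T)N^{-P}$. Since $\|\hat F\|\le CN$ and $T\le N$, this error is negligible for $t\le N^p$ if $P$ is large enough.

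By Eq.~(\ref{F}), $\hat F/\sqrt{NM}=M^{-1/2}\sum_jF_j(a_j+a_j^\dagger)+O(\epsilon)$, with $F_0=1$. Conjugation by $\cU_0$ changes this by $O(\epsilon)$, because all its generators have $k\ge1$. The modes $j\ne0$ have sharp occupation numbers in $\xi$, so $\langle a_j\rangle=0$. Writing $a=a_0$, we find
\begin{equation}
x_{\bf m}(t)=M^{-1/2}\,{\rm Re}\,\langle\xi(t),a\,\xi(t)\rangle+O(\epsilon),\qquad 0\le t\le N^p .
\label{sig}
\end{equation}

The state $\xi(0)$ is found by Hepp's method \cite{hep}. Pass to the frame rotating with $H_0$ and to the time $\tau=t/T$. On $\cF_J$, the only part of $Z$ of total order one is the resonant linear drive. For all other terms $k+l\ge2$, and hence $\epsilon^kT^{1-l}\le\vartheta$, because $2\epsilon\le\vartheta$. The generator is thus
\begin{equation}
M:\!g\big(\tau;a^\dagger/\sqrt M,a/\sqrt M\big)\!:+\,O(\vartheta),\qquad
g=if(\tau)(\zeta^*-\zeta)+\vartheta g_1(\tau;\zeta^*,\zeta),
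\end{equation}
where $g_1$ is a real-valued polynomial with bounded coefficients. The remainder collects the terms containing the fixed numbers $m_j$, $j\ne0$, which are smaller by a factor $1/M$.

Solve $i\,d\zeta/d\tau=\partial g/\partial\zeta^*$ with $\zeta(-1)=0$. This gives $\zeta(0)=1+O(\vartheta)$. The displacement $a\to a+\sqrt M\zeta(\tau)$ cancels the linear part of the generator. The scalar part gives a phase. A part of degree $d\ge2$ has a coefficient $O(\vartheta M^{1-d/2})$, so its action on $|{\bf m}\rangle$ has norm $O(\vartheta)$. The cutoffs are negligible because the displaced states are tame. Duhamel's formula now shows that, up to a phase and a norm error $O(\vartheta)$, the driven mode is left in the number state $|m_0\rangle$ displaced by $\alpha=\sqrt M\zeta(0)$. We denote it by $|\alpha,m_0\rangle$ and put $\bar n=|\alpha|^2$. Note that $\alpha$ does not depend on ${\bf m}$.

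The evolution for $t\ge0$ conserves $\cN$, and both $\xi(0)$ and its approximation are tame. The norm error therefore changes Eq.~(\ref{sig}) by only $O(\vartheta)$ at all times. With $n=a^\dagger a$, this evolution gives
\[
a(t)=e^{-i\omega(n)t}a,\qquad \omega(n)=\cE(n+1,\{m_j\})-\cE(n,\{m_j\}).
\]
For ${\bf m}=0$ we obtain Eq.~(\ref{long}).

Let $\omega'+\kappa n$ be the tangent at $n=\bar n$ to the polynomial $\omega(n)$ for ${\bf m}=0$. Equation (\ref{E}) gives the stated estimates of $\omega'$ and $\kappa$. For $n\le N$ it also gives
\[
\Big|\omega(n)-\omega'-\kappa n-\sum_{j\ne0}\kappa_jm_j\Big|\le\frac{C}{N^2}\big[(n-\bar n)^2+n+1\big].
\]
The operator in square brackets, applied to $|\alpha,m_0\rangle$, gives a vector of norm $O(M)$, and $a$ gives one of norm $O(\sqrt M)$. By the Schwarz inequality,
\begin{equation}
x_{\bf m}(t)={\rm Re}\Big\{e^{-i(\omega'+\sum_{j\ne0}\kappa_jm_j)t}\,
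\frac{\langle\alpha,m_0|e^{-i\kappa nt}a|\alpha,m_0\rangle}{\sqrt M}\Big\}+O(\vartheta+tM/N^2).
\label{xm}
\end{equation}
For $m_0=0$ the matrix element is $\alpha\exp[|\alpha|^2(e^{-i\kappa t}-1)]$. This proves part (i).

For part (ii) we need a bound on the contribution of high levels. Let $e(t)=\langle\cH\rangle_t+C$, with $C$ so large that $e\ge c\langle\cN'\rangle+1$. Equation (\ref{F}) gives $|\langle\hat F\rangle|\le C\sqrt{Ne}$. We also have $d\langle\cH+\lambda\hat F\rangle/dt=\dot\lambda\langle\hat F\rangle$ and $|\lambda|+|\dot\lambda|\le C\epsilon/T$. Integration yields $\sup e\le e(-T)+C\sqrt{M\sup e}$. Hence every initial eigenstate satisfies
\begin{equation}
|x(t)|\le C\sqrt{e(-T)}\qquad\text{for all }t .
\end{equation}
By Eq.~(\ref{low}) and the growth of $V$, ${\rm Tr}\,e^{-\beta\cH/2}$ is bounded uniformly in $N$. Consequently the Gibbs weights converge to those of $H_0$. Also, the contribution to $x$ of all levels above the first $\ell$ tends to zero as $\ell\to\infty$, uniformly in $t$ and in large $N$. The same holds for the leading term in Eq.~(\ref{xm}), which is bounded by $C\sqrt{1+m_0}$.

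For fixed $\ell$, choose $J$ to contain all modes occupied in the first $\ell$ levels, and apply Eq.~(\ref{xm}). Then let $\ell$ grow slowly enough with $N$. It follows that $x$ equals, up to $o(1)$, the average of the leading term of Eq.~(\ref{xm}) with weights proportional to $e^{-\beta\sum\omega_jm_j}$. For $j\ne0$ the geometric series gives $1/z_j$. The displaced thermal state of mode $0$ is a Gaussian mixture of coherent states $|\alpha'\rangle$, with mean $\alpha$ and variance $(e^{\beta\omega_0}-1)^{-1}$. The Gaussian average of $\alpha'\exp[|\alpha'|^2(e^{-i\kappa t}-1)]$ is $\alpha z_0^{-2}\exp[\bar n(e^{-i\kappa t}-1)/z_0]$. This gives Eq.~(\ref{th}) and completes the proof.

To apply the theorem one must verify (A) or (B). Let $w$ be proportional to a coupling constant $g\ge0$. Since $D+2K$ is invertible, the implicit function theorem shows that $\varphi$ and $\mu$ are analytic in $g$. On the full one-atom space, where $D\varphi=0$, the quadratic forms of $D^2+2D^{1/2}KD^{1/2}$ then form an analytic family with fixed domain and compact resolvent. By the Rellich--Kato theorem \cite{kato}, all frequencies and mode functions can be labelled so as to be analytic for $g\ge0$. An integer relation among the frequencies thus holds either identically or on a discrete set of $g$. There are countably many relations, so it is enough to show that none holds identically.

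In particular, (B) holds for all but countably many $g$ if the one-atom excitation energies of the trap are rationally independent. Such traps exist in every dimension. In a harmonic trap with rationally independent frequencies, the levels are simple and the squares of the eigenfunctions are linearly independent. By Baire's theorem, some bounded continuous perturbation has rationally independent first-order level shifts. By analyticity, all but countably many multiples of it give a trap of the required kind.

The isotropic harmonic trap of Ref.~\cite{pit} needs more care, because it is completely resonant at $g=0$. In three dimensions, take
\[
V=r^2/2,\qquad w=g\,e^{-r^2/2r_0^2},\qquad s=(1+r_0^2)^{-1},
\]
with $r_0$ transcendental, which excludes only countably many ranges. The breathing mode is the spherically symmetric branch with $\omega_0=2$ at $g=0$. We show that {\it (A) holds for it, and $b\ne0$, for all but countably many $g>0$.}

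Let $e$ be a real oscillator state with $L$ quanta and angular momentum $l$. To first order in $g$, its frequency is $L+(\varphi^2,e^2-\varphi^2)+(\varphi e,\varphi e)\equiv L+\gamma\Delta_{Ll}(s)$, where $\gamma=gr_0^3s^{3/2}$. In terms of the oscillator lowering operators ${\bf c}$,
\[
e^{i{\bf k}\cdot{\bf r}}=e^{-k^2/4}e^{i{\bf k}\cdot{\bf c}^\dagger/\sqrt2}e^{i{\bf k}\cdot{\bf c}/\sqrt2}.
\]
In Fourier space, each interaction integral is therefore $\gamma$ times the average of a polynomial over an isotropic Gaussian with $\langle k^{2p}\rangle=(2p+1)!!\,s^p$. This gives
\begin{equation}
\Delta_{Ll}(s)=\sum_{p=1}^L\big[(-1)^p+\delta_{pL}\big]c_ps^p,\qquad
c_p=\frac{(2p+1)!!}{2^p(p!)^2}\int\frac{d\hat{\bf k}}{4\pi}\,\|(\hat{\bf k}\cdot{\bf c})^pe\|^2 .
\end{equation}
The $c_p$ are positive rational numbers. Thus $\Delta_{11}=0$, and for $L\ge2$ the polynomial $\Delta_{Ll}$ has degree $2\lfloor L/2\rfloor$ and a positive leading coefficient. From $\|{\bf c}\cdot{\bf c}\,e\|^2=L(L+1)-l(l+1)$ we get $c_2=[3L^2-L-l(l+1)]/16$.

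Suppose that $q\omega_0=\sum_{j\ne0}m_j\omega_j$ identically in $g$, with integers $q\ge1$ and $m_j\ge0$. Then
\begin{equation}
2q=\sum_{j\ne0}m_jL_j,\qquad q\,\Delta_{20}(s)=\sum_{j\ne0}m_j\Delta_{L_jl_j}(s).
\label{rel}
\end{equation}
Since $s$ is transcendental, the second relation is an identity of polynomials. Its left side has degree two, so no mode with $L\ge4$ can occur on the right. The coefficient of $s^2$ in $\Delta_{Ll}/L$ is $5/8$ for the breathing mode. For the other remaining modes, $(L,l)=(1,1),(2,2),(3,1),(3,3)$, it is $0$, $1/4$, $11/24$, $1/4$. All of these are smaller than $5/8$, so the two relations (\ref{rel}) are incompatible. This establishes (A).

It remains to calculate $b$ for small $g$. Only spherically symmetric modes are forced in Eq.~(\ref{Q}), and the forces are $O(g)$. Exactly one denominator is small, namely $\omega_*-2\omega_0=O(g)$, where $\omega_*$ belongs to the mode with $L=4$, $l=0$. All other terms of the sum contribute $O(g^2)$.

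Let $e_n$ be the radial oscillator state with $L=2n$, and write $\int e_me_ne^{i{\bf k}\cdot{\bf r}}=e^{-y}R_{mn}(y)$, with $y=k^2/4$. The generating function of the Laguerre polynomials gives
\begin{gather*}
R_{01}=\sqrt{\tfrac23}\,y,\quad R_{02}=\sqrt{\tfrac2{15}}\,y^2,\quad R_{11}=1-\tfrac43y+\tfrac23y^2,\quad
R_{12}=\tfrac2{\sqrt{45}}(5y-4y^2+y^3),\\
R_{22}=1-\tfrac83y+\tfrac{44}{15}y^2-\tfrac{16}{15}y^3+\tfrac2{15}y^4 .
\end{gather*}
We have $\langle y^2\rangle=15s^2/16$, and we put $W=\langle y^4-4y^3+y^2\rangle=15s^2(63s^2-112s+16)/256$. To first order in $g$, at $I_0=1$,
\begin{align*}
\overline{E_4}&=\gamma\big\langle\tfrac12(R_{11}-1)^2-R_{01}^2\big\rangle=\tfrac29\gamma W,\\
G_{*,2\omega_0}&=\gamma\langle R_{01}R_{12}\rangle=\sqrt{\tfrac8{135}}\,\gamma\big(W+4\langle y^2\rangle\big),\\
\omega_*-2\omega_0&=\gamma\big\langle R_{22}-1+R_{02}^2-2(R_{11}-1+R_{01}^2)\big\rangle=\tfrac4{15}\gamma W .
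\end{align*}
Substitution in Eq.~(\ref{Q}) yields
\begin{equation}
b=-\frac{10}{3}\,\gamma s^2\,\frac{63s^2-112s+48}{63s^2-112s+16}+O(g^2).
\label{b}
\end{equation}
The coupling to the second radial mode thus matters even at first order in $g$. Neither quadratic polynomial in Eq.~(\ref{b}) vanishes at a transcendental $s$, so $b\ne0$ for small $g>0$. For general $g$, the sums in Eq.~(\ref{Q}) are matrix elements, between analytic vectors, of the resolvent of the linearized Hartree equation at the frequencies $0$ and $2\omega_0$. Hence $b$ is meromorphic in $g>0$, and its zeros are isolated. This proves the assertion.

The limits of the result should be stated. The interaction is bounded and fixed as $N\to\infty$, so the Gross--Pitaevskii scaling is not covered. The relative amplitude $\epsilon$ must tend to zero, although an arbitrarily small inverse power of $N$ suffices. The temperature is fixed on the scale of the trap levels. Finally, the constants in the error bounds depend on the distance from the resonances, and we have not estimated them for any particular experiment.

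In conclusion, the collapse and revival of a driven collective mode follow from the many-body Schr\"odinger equation in the mean-field regime. In the absence of resonances the drive prepares a coherent state of one dressed oscillator, and at zero temperature one classical coefficient fixes both time scales. This holds for the breathing mode of an isotropic trap at almost every strength and range of a Gaussian interaction. At a fixed positive temperature and under condition (B), the other modes can lower the revivals but do not remove them.

\end{document}
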